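\documentclass[11pt]{article}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}

\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\width}{width}

\begin{document}

\title{Fully Dynamic Planar Width in Subpolynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the exact width of a set of $n$ points in the plane can be
maintained under arbitrary insertions and deletions in worst-case time
$2^{\O(\sqrt{\log n})}$ per update, deterministically and in linear space.
The best previous bound was $\O(\sqrt n\log^3 n)$ amortized.  Whether the
width exceeds a fixed threshold can be maintained in time $\O(\log^3 n)$.
We also prove that algorithms which certify the exact width by combining
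inequalities, as ours does, need $2^{\Omega(\log^{1/4}n)}$ steps per update.
Polylogarithmic time is therefore impossible for algorithms of this type.
\end{abstract}

\section{Introduction}

The {\em width} of a planar point set is the smallest distance between two
parallel lines that enclose it.  Some optimal pair of lines passes through an
edge of the convex hull, so the width can be computed by one scan around the
hull \cite{HouTou}.  It is much harder to keep the width up to date as points
are inserted and deleted.  A single update can hide or expose almost all of
the hull edges, and can change the vertex opposite almost every edge.

Early work on this problem relaxed it in various ways.  Janardan \cite{Jan}
and Rote, Schwarz, and Snoeyink \cite{RotSchSno} maintained approximations.
Agarwal and Sharir \cite{AgaSha} compared the width with a fixed threshold, in
$\O(\log^3 n)$ amortized time per update, when all updates are given in
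advance.  Eppstein first treated random update sequences \cite{Epp96}, and
then gave an exact algorithm for all sequences with amortized update time
$\O(kn^\epsilon)$, where $k$ is the number of hull features changed by the
update \cite{Epp00}.  Later data structures for three-dimensional hulls
\cite{Cha20} reduce the factor $n^\epsilon$ to a polylogarithm.  This is
efficient for insertions alone or deletions alone, but in a mixed sequence $k$
can be linear at every step.  Chan \cite{Cha03} obtained the first sublinear
bound for mixed sequences, $\O(\sqrt n\log^3 n)$ amortized time per update.
To our knowledge it has not been improved; see \cite{Cha20,AhnBae} for more
recent accounts.

Here we maintain the exact width in worst-case time $2^{\O(\sqrt{\log n})}$
per update and linear space.  This is $\O(n^\epsilon)$ for every $\epsilon>0$,
so it removes both the factor $k$ and the amortization from Eppstein's
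theorem, and improves Chan's bound by a factor of $n^{1/2-o(1)}$.  For a fixed
threshold we obtain worst-case time $\O(\log^3 n)$, matching the bound of
Agarwal and Sharir without advance knowledge of the updates.  One would like
polylogarithmic time for the exact width as well.  We show that this cannot be
achieved in a model of computation that includes our algorithm: in that model,
some sequences of $n$ updates require $2^{\Omega(\log^{1/4}n)}$ steps per
update.  This lower bound does not apply to unrestricted algorithms, and its
exponent does not match that of the upper bound.

Our starting point is the convex hull structure of Overmars and van Leeuwen
\cite{OveVL}.  It provides a superset of the hull edges that changes very
little in each update.  We sort this superset by slope into a search tree.
Each node of the tree describes the hull within its own range of slopes, using
only the edges in that range, and the description is correct whenever at least
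one of those edges is on the hull.  Hiding or exposing a whole subtree then
requires no work inside it.  To search the tree, we store enough information
at each node to rule out all but two of its children.  This second idea is
modeled on the compact Voronoi diagram of McAllister, Kirkpatrick, and
Snoeyink \cite{McAKirSno}, which narrows a nearest neighbor query among convex
sites to two candidates.

\section{Envelopes and Bridges}

We use the real RAM with square roots, and make no general position
assumption.  Logarithms are binary.

The {\em line} of a point $(a,b)$ is the function $x\mapsto b-ax$.  The {\em
envelope} $F_S$ of a nonempty finite set $S$ is the maximum of the lines of
its points.  Thus $F_S(x)$ is the intercept of the line of slope $x$ that
supports $S$ from above.  The envelope is convex and piecewise linear, and its
{\em breakpoints}, the values of $x$ at which it changes from one line to
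another, are the slopes of the upper hull edges.  The breakpoints of a sum of
envelopes are those of all its terms.  A {\em vertex} of such a sum is the
point of its graph at a breakpoint.  We write $\phi(x)=\sqrt{1+x^2}$.

\begin{lemma}\label{lem:width}
The width of $S$ is the minimum of the horizontal extent of $S$ and of the
ratios $y/\phi(x)$, over all vertices $(x,y)$ of $F_S+F_{-S}$.
\end{lemma}

\begin{proof}
The narrowest enclosing strip of slope $x$ has width
$(F_S(x)+F_{-S}(x))/\phi(x)$.  Unless $S$ is a single point, some optimal
strip has a hull edge on its boundary \cite{HouTou,Epp00}.  That edge is
vertical, or its slope is a breakpoint of $F_S$ or of $F_{-S}$.
\end{proof}

The horizontal extent is easily maintained in logarithmic time, so we
concentrate on the vertices.

\begin{lemma}[Overmars and van Leeuwen \cite{OveVL}]\label{lem:bridges}
For a dynamic set $S$ of $n$ points, we can maintain a set of at most $n$
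nonvertical segments with endpoints in $S$, called {\em bridges}, that
includes every edge of the upper hull.  The space is linear.  Each update
takes worst-case time $\O(\log^2 n)$, and creates and destroys $\O(\log n)$
bridges.
\end{lemma}

These are the upper common tangents stored at the nodes of a balanced tree on
the points in left-to-right order.  Among points on one vertical line only the
highest is placed in that tree, and when a tangent passes through several
points we use the two outermost as its endpoints.  It follows that every
breakpoint $x$ of $F_S$ is the slope of a bridge whose endpoints give the two
lines of $F_S$ that meet at $x$.

\section{A Tree of Slopes}\label{sec:tree}

Let $S_1,\dots,S_s$ be a constant number of dynamic point sets, with envelopes
$F_1,\dots,F_s$.  For the width we will take $S_1=S$ and $S_2=-S$.  For
$J\subseteq\{1,\dots,s\}$ write $F_J=\sum_{j\in J}F_j$.

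We store the distinct slopes of all bridges, in order, at the leaves of a
search tree, whose shape will be chosen later.  Each leaf holds the bridges of
its slope.  The {\em interval} $I_v$ of a node $v$ is the smallest closed
interval containing the slopes below $v$.  We say that $j$ is {\em present} at
$v$ if some bridge of $S_j$ is stored below $v$, and {\em active} at $v$ if
$F_j$ has a breakpoint in $I_v$.  An active index is present.  We do not keep
track of which indices are active, since one update may change this at very
many nodes.

For each $j$ present at $v$, the node stores a {\em left line} and a {\em
right line}, chosen from a set of {\em candidates}.  At a leaf, the candidates
are the lines of the endpoints of its bridges of $S_j$.  At an internal node,
they are the left and right lines stored for $j$ by the children.  The left
line is the highest candidate immediately to the left of $I_v$, and the right
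line is the highest candidate immediately to the right of $I_v$.

An internal node $v$ also classifies each child $u$, for each $j$ present at
$v$.  It finds the highest of its own candidates immediately to the left of
$I_u$, and the highest immediately to the right of $I_u$.  If these two lines
differ and $j$ is present at $u$, then $u$ is {\em open} for $j$.  Otherwise
$u$ is {\em closed} for $j$, and the first of the two lines is its {\em
cover}.

\begin{lemma}\label{lem:active}
Suppose $j$ is active at $v$.  Then the left and right lines of $v$ are the
lines of $F_j$ immediately to the left and right of $I_v$.  A child $u$ of $v$
is open for $j$ if and only if $j$ is active at $u$.  If $u$ is closed, its
cover equals $F_j$ on $I_u$.
\end{lemma}

\begin{proof}
Every candidate, at any node, is the line of a point of $S_j$, and so is at
most $F_j$.  Hence, if the line of $F_j$ at some position is a candidate, it
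is the highest candidate there.  We use induction on the height of $v$.  At a
leaf, both lines meeting at the breakpoint are candidates by
Lemma~\ref{lem:bridges}.

Let $v$ be internal, and consider a position immediately to the left or right
of the interval of a child.  There is a breakpoint of $F_j$ in $I_v$; by
symmetry assume that there is one to the left of the position.  The nearest
such breakpoint lies in the interval of some child $w$, at which $j$ is
therefore active.  The position is to the right of $I_w$, and no breakpoint
separates it from $I_w$.  By induction, the line of $F_j$ at this position is
the right line of $w$, which is a candidate at $v$.

So $v$ finds the true lines of $F_j$ on both sides of every $I_u$, and in
particular on both sides of $I_v$.  By convexity, the lines on the two sides
of $I_u$ are equal exactly when $I_u$ has no breakpoint, and then $F_j$
follows that line throughout $I_u$.
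\end{proof}

To {\em shift} a point set by a line $\ell$ is to replace each point $(x,y)$
by $(x,y+\ell(x))$.  For each set $J$ of indices present at $v$ we now define
a point set $V_v^J$, which is represented only implicitly.  Let
$V_v^\emptyset$ be empty.  For nonempty $J$ and a leaf of slope $x$, let
$V_v^J$ consist of the point $(x,y)$, where $y$ is the sum over $j\in J$ of
the values of the left lines at $x$.  For an internal node, let $V_v^J$ be the
union of one {\em block} for each child $u$.  The block is $V_u^{J'}$, where
$J'$ consists of the indices in $J$ for which $u$ is open, shifted by the sum
of the covers of $u$ for the indices in $J\setminus J'$.  Each node records
which of its blocks are empty.

\begin{lemma}\label{lem:vertices}
If every index in $J$ is active at $v$, then $V_v^J$ is the set of vertices of
$F_J$ over $I_v$.
\end{lemma}

\begin{proof}
For a leaf this is immediate from Lemma~\ref{lem:active}.  For a child $u$ of
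an internal node, that lemma shows that $J'$ is the set of indices in $J$
active at $u$, and that on $I_u$ the function $F_J$ is $F_{J'}$ plus the
covers.  By induction, the block of $u$ is the set of vertices of $F_J$ over
$I_u$.  Every breakpoint in $I_v$ lies in some $I_u$.
\end{proof}

At other nodes $V_v^J$ need not describe the envelopes, but it is still a
well-defined set of points over $I_v$ with distinct abscissae.  Nothing more
is needed in the next section.  Note also that everything stored at a node
depends only on its subtree.

\section{Finding the Lowest Curve}\label{sec:curves}

A {\em curve} is a function of the form $\alpha+\beta x+\gamma\phi(x)$.  The
curves form a three-dimensional vector space containing all lines.  Each curve
is affine, strictly convex, or strictly concave, so a nonzero curve has at
most two zeros.  Consequently there is exactly one curve through any three
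points with distinct abscissae.

A curve {\em supports} a point set if it passes through one of the points, a
{\em contact}, and none of the points is below it.  A {\em tripod} for three
sets is a curve that supports each of them, together with a contact in each.
For the vertices of a single envelope, one may picture a circle tangent to
three chains of hull edges.

From now on, suppose that all leaves of the tree have the same depth and that
a node of height $i$ has at most $2^{i+1}$ children.  We store at each node
$v$, for each $J$, a tripod for every three nonempty blocks of $V_v^J$.  We
first show how to use the tripods, and then that they exist and can be
computed from those lower in the tree.

\begin{lemma}\label{lem:three}
Let $I_1,I_2,I_3$ be disjoint intervals in left-to-right order, and let $g$ be
a curve with $g(x_l)\le0$ at given points $x_l\in I_l$, for $l=1,2,3$.  In
constant time we can find one of the intervals throughout which $g\le 0$.
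\end{lemma}

\begin{proof}
If $g$ is convex, take $I_2$.  Otherwise $g$ is concave.  Take $I_1$ if
$g'(x_2)\ge0$, and $I_3$ if not.
\end{proof}

\begin{lemma}\label{lem:search}
Let $v$ have height $i$, with tripods stored throughout its subtree, and let
$V$ be a nonempty shifted copy of $V_v^J$.  Suppose that a subroutine returns,
for any $p\in V$, a curve $c_p$ through $p$, and that any two of these curves
are identical or have no intersection over $I_v$.  Then the curve $c_p$ that
is lowest over $I_v$ supports $V$, and we can find it and $p$ using
$\O((i+1)2^i)$ subroutine calls and additional time.
\end{lemma}

\begin{proof}
The curves are totally ordered over $I_v$.  The lowest is on or below each
$c_p$, hence on or below each $p$, so it supports $V$.

We search recursively, keeping the lowest curve $c$ returned so far, and
adding up the shifts as we descend.  A shifted tripod is a tripod for the
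shifted blocks.  At a leaf we call the subroutine on its point.  At an
internal node, as long as three nonempty blocks remain, we take the tripod $f$
of three of them, call the subroutine on its three contacts, and update $c$.
Now $c-f\le0$ at the contacts.  Lemma~\ref{lem:three} gives one of the three
blocks over whose interval $c\le f$.  Each point $p$ of that block is on or
above $c$, so $c_p$ is not lower than $c$, and we discard the block.  When at
most two blocks remain, we search them recursively.

The cost satisfies $T(i)\le 2T(i-1)+\O(2^i)$, so $T(i)=\O((i+1)2^i)$.
\end{proof}

The existence statement in the next lemma is a case of a known fact about
common tangents of well-separated convex sets \cite{Cap}.  Our proof of it
also gives the algorithm.

\begin{lemma}\label{lem:tripod}
Let $v$ have height $i\ge1$, with tripods stored at all its proper
descendants.  Any three nonempty blocks $A_1,A_2,A_3$ of $V_v^J$ have a
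tripod, and we can find one in time $\O(i^38^i)$.
\end{lemma}

\begin{proof}
We show by induction on $e=0,1,2,3$ that, given a point $p_l\in A_l$ for each
$l>e$, we can find a curve that passes through these points and supports
$A_1,\dots,A_e$, together with its contacts, in time $\O((i2^i)^e)$.  For
$e=0$ we interpolate three points, and $e=3$ is the lemma.

Let $e>0$.  For $p\in A_e$, let $c_p$ be the curve obtained from the case
$e-1$ with $p_e=p$.  We claim that the difference $c_p-c_q$ of two such curves
has a zero in the interval of each block $A_l$ with $l\ne e$.  For $l>e$, both
curves pass through $p_l$.  For $l<e$, both support $A_l$, so the difference
is nonnegative at the contact of $c_p$ and nonpositive at the contact of
$c_q$.  This proves the claim.

A difference that is not identically zero therefore has no further zero in the
interval of $A_e$.  Lemma~\ref{lem:search} applies to $A_e$, and finds a curve
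$c_p$ supporting it with $\O(i2^i)$ calls to the case $e-1$.
\end{proof}

The recursion in this proof is nested only three deep, however tall the tree
is, because a search reads tripods and never computes them.

\section{Dynamic Width}

It remains to choose the shape of the tree.

\begin{theorem}\label{thm:main}
The width of a set of $n$ points in $\R^2$ can be maintained under insertions
and deletions, deterministically, in space $\O(n)$ and worst-case time
$\O(2^{9\sqrt{\log n}})$ per update.
\end{theorem}

\begin{proof}
We maintain the bridges of $S_1=S$ and $S_2=-S$ by Lemma~\ref{lem:bridges}.
Their $M=\O(n)$ slopes are kept in a B-tree whose degree depends on the
height.  A nonroot node of height $i\ge1$ has between $2^i$ and $2^{i+1}$
children, and a root of height $h\ge1$ has between $2$ and $2^{h+1}$.  The
usual rebalancing rules apply.  A node with too many children is split evenly.
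A node with too few is merged with a neighboring sibling, and the result is
split evenly if it is too large.  Thus a change to one leaf alters the
subtrees of only $\O(1)$ nodes at each height.

A nonroot node of height $i$ has at least $2^{i(i+1)/2}$ leaves below it.
Hence $M\ge 2^{h(h-1)/2}$, and $h\le\sqrt{2\log n}+\O(1)$.  An internal node
of height $i$ uses space $\O(8^i)$, so the internal nodes together use
$\O(8^h+M\sum_i 8^i2^{-i(i+1)/2})=\O(n)$.

An update changes $\O(\log n)$ bridges, which we process one at a time.  Each
leaf keeps its candidates in priority queues, so its left and right lines can
be updated in time $\O(\log n)$.  We then recompute from scratch, from the
bottom up, every internal node whose subtree has changed.  At height $i$, the
information of Section~\ref{sec:tree} takes time $\O(4^i)$ by brute force, and
the $\O(8^i)$ tripods take time $\O(i^364^i)$ by Lemma~\ref{lem:tripod}.  The
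total time is $\O(\log^2n+h^364^h\log n)$.  This is within the stated bound,
since $6\sqrt2<9$.

If the horizontal extent of $S$ is zero, so is its width.  Otherwise both
indices are active at the root $v$, and by Lemma~\ref{lem:vertices},
$V_v^{\{1,2\}}$ is the vertex set of $F_S+F_{-S}$.  We apply
Lemma~\ref{lem:search}, letting $c_p$ be the multiple of $\phi$ that passes
through $p$.  Distinct multiples of $\phi$ never meet, and the lowest one
belongs to the vertex minimizing $y/\phi(x)$.  By Lemma~\ref{lem:width} we
obtain the width in additional time $\O((h+1)2^h)$.
\end{proof}

\begin{corollary}
Within the same bounds, we can maintain a constant number of planar point sets
and find the distance from a query point in the Minkowski sum of their hulls
to the boundary of the sum.  In particular, we can maintain the minimum
perimeter of a rectangle enclosing a point set.
\end{corollary}

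\begin{proof}
Use the same tree for $S_1,\dots,S_s$.  Each envelope is either active at the
root or is a single line, which we treat as a shift.  If $\ell$ is the line of
the query point, its distance to the supporting line of the upper edge
corresponding to a vertex $(x,y)$ of $F_1+\dots+F_s$ is $(y-\ell(x))/\phi(x)$.
We minimize this by Lemma~\ref{lem:search}, using curves $\ell+\gamma\phi$.
Lower edges are handled symmetrically, and the two vertical supporting lines
directly.

For the rectangle, take the four rotations of $S$ by multiples of a right
angle.  The support function of the sum, in any direction, is half the
perimeter of the smallest enclosing rectangle aligned with that direction.
Its minimum is the distance from the origin to the boundary of the sum.
\end{proof}

When the width is only to be compared with a fixed number, the coefficient of
$\phi$ is fixed.  Two contacts then do the work of three, and the search no
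longer branches.

\begin{theorem}\label{thm:decision}
For any $w$ fixed in advance, we can maintain whether $\width(S)\le w$ under
insertions and deletions, in space $\O(n)$ and worst-case time $\O(\log^3n)$
per update.
\end{theorem}

\begin{proof}
Use an AVL tree for the structure of Section~\ref{sec:tree}, and replace each
point $(x,y)$ of each $V_v^J$ by $(x,y-w\phi(x))$.  This commutes with shifts.
By Lemma~\ref{lem:width}, it suffices to find the lowest point at the root.
In place of tripods, whenever both blocks of $V_v^J$ are nonempty we store the
line that supports both.  The lowest point is then found in time $\O(\log n)$
by descending to the left block when this line has nonnegative slope, to the
right block when it has negative slope, and to the only nonempty block when
there is no stored line.

We compute the line $\tau$ supporting a left block $A$ and a right block $B$
by the simultaneous descent of Overmars and van Leeuwen \cite{OveVL}.  Fix an
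abscissa $x_0$ strictly between the two blocks.  We repeatedly replace $A$ or
$B$ by one of its own blocks that $\tau$ still touches, until both are leaves.
A set with only one nonempty block is replaced by that block.  Suppose that
$A$ has stored line $\alpha$.  If some point of $B$ is below $\alpha$, then
$\tau$ has smaller slope than $\alpha$ and touches the left block of $A$.
Otherwise its slope is at least that of $\alpha$, and it touches the right
block.  A symmetric test applies to $B$ and its stored line $\beta$.

If one of the sets is a leaf, the test for the other takes constant time.
Otherwise $\alpha-\beta$ has constant sign, possibly zero, on at least one
open side of $x_0$.  Its sign on the right tells whether $B$ has a point below
$\alpha$, and its sign on the left tells whether $A$ has a point below
$\beta$.  So one of the two tests can always be made in constant time, and
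$\tau$ is found in time $\O(\log n)$.  An update changes $\O(\log n)$ bridges,
each of which causes $\O(\log n)$ nodes to be recomputed.
\end{proof}

\section{A Lower Bound}

We now show that, for a class of algorithms containing ours, the exact problem
has no polylogarithmic solution.  As in Fredman's semigroup model for range
searching \cite{Fre}, we charge only for combining stored partial results.  As
in Erickson's lower bounds for Hopcroft's problem \cite{Eri}, the hard inputs
are configurations with many incidences.

An {\em estimate} is a statement that $c(x)\le G(x)$ for all $x\in X$.  Here
$c$ is a curve, the {\em domain} $X$ is an arbitrary subset of $\R$, and $G$
is one of $F_S$, $F_{-S}$, and $F_S+F_{-S}$.  In one {\em step}, an algorithm
may derive an estimate in any of three ways.
\begin{enumerate}
\item From a point of $S$ with line $\ell$, derive $\ell\le F_S$ or
$-\ell\le F_{-S}$, with domain $\R$.
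\item Add an estimate for $F_S$ to an estimate for $F_{-S}$, intersecting
their domains.
\item From estimates $(c_1,X_1)$ and $(c_2,X_2)$ for the same $G$, derive any
estimate $(c,X)$ for $G$ such that each $x\in X$ has an $l$ with $x\in X_l$
and $c(x)\le c_l(x)$.
\end{enumerate}
An estimate remains available until a point used in its derivation is deleted.
An algorithm {\em certifies the width} if, after every update, it has an
available estimate $\width(S)\,\phi\le F_S+F_{-S}$ whose domain contains all
breakpoints (if there are any).  All other computation and storage are free,
and the algorithm may know the updates in advance.

The algorithm of Theorem~\ref{thm:main} certifies the width in
$2^{\O(\sqrt{\log n})}$ steps per update.  To see this, regard each tripod of
$V_v^J$ as an estimate for $F_J$ on the abscissae of its three blocks.  The
curve returned by Lemma~\ref{lem:search} is at most a shifted tripod on each
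discarded block, and at most a sum of lines at each leaf reached.  Its
estimate can therefore be derived with a constant number of steps for each
such block or leaf.  By the induction in Lemma~\ref{lem:tripod}, new tripods
are also derived in a number of steps proportional to the running time.  The
estimates at a node use only endpoints of bridges below it, so they stay
available until the node is recomputed.

Our plan is to make the width be attained at many slopes simultaneously, in a
different way at each of many times.  We first arrange this for parabolas.

\begin{lemma}\label{lem:parabolas}
For each $r\ge2$ there are $m$ distinct polynomials $P_1,\dots,P_m$ of degree
at most two, where $2^r\le m\le2^{\O(r^4)}$, a set $Z$ of at most $2m$ points
with distinct abscissae, and finite families of intervals
$H_0=\emptyset,H_1,\dots,H_m$ with $\sum_t|H_t\mathbin\triangle H_{t-1}|\le16m$,
that have the following property.  Call a point of $Z$ {\em visible} at time
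$t$ if its abscissa lies in no interval of $H_t$.  Then at each time $t\ge1$,
no visible point is below $P_t$, and at least $2^r$ visible points are on
$P_t$.
\end{lemma}

The proof needs some preparation.  We choose positive reals
$B,\sigma,\eps_0,\eps_1,\dots,\eps_r$, in this order, algebraically
independent over the rationals.  We take $B$ sufficiently large in terms of
$r$, then $\sigma$ sufficiently small, then $\eps_0\in(1,2)$, and then each
further $\eps_j$ sufficiently small in terms of all earlier choices.  Put
$\eps_{r+1}=\eps_{r+2}=0$.  The constants in terms of the form $\O(\eps_j)$
below depend only on $r$ and $B$.

A binary string $\nu$ of length $j\le r$ has {\em depth} $j$ and {\em class}
$(j,e)$, where $e$ is its last bit.  The empty string has class $(0,0)$.
Define
\[
a_\nu=\eps_0+\sum_{i=1}^j\nu_i\eps_i,\qquad u_\nu=1/a_\nu,\qquad
g_\nu(u)=B^{2j+e}\,(a_\nu u-1)\bigl((a_\nu+\eps_{j+1})u-1\bigr).
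\]
We may assume $1\le a_\nu\le3$.  For $j<r$ the roots of $g_\nu$ are $u_{\nu0}$
and $u_{\nu1}$, and its derivative there is $\pm B^{2j+e}\eps_{j+1}$.  For
$j=r$ it has a double root at $u_\nu$.  The letters $\lambda$ and $\mu$ will
denote strings of length $r$, and $\lambda|i$ the prefix of length $i$.  If
$\lambda|i$ has class $(i,e)$, then since $u_\lambda$ is within
$\O(\eps_{i+2})$ of a root of $g_{\lambda|i}$,
\begin{equation}\label{eq:path}
g_{\lambda|i}(u_\lambda)=\O(\eps_{i+2}),\qquad
|g'_{\lambda|i}(u_\lambda)|=B^{2i+e}\eps_{i+1}+\O(\eps_{i+2}).
\end{equation}

There are exponentially many $g_\nu$, but they lie in a lattice of small rank.
For a class $(j,e)$, put $A=(\eps_0+e\eps_j)u-1$ and $A^+=A+\eps_{j+1}u$.  A
{\em component} of that class is a polynomial
\[
B^{2j+e}\bigl(K\,AA^+ + L\,u(A+A^+)+M\,u^2\bigr),
\]
where $K$ is an integer, and $L$ and $M$ are a linear and a quadratic form in
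$\eps_1,\dots,\eps_{j-1}$ with integer coefficients (both zero if $j\le1$).
Its {\em coordinates} are $K$ and the coefficients of $L$ and $M$.  The
polynomial $g_\nu$ is the component with $(K,L,M)=(1,z,z^2)$, where
$z=\sum_{1\le i<j}\nu_i\eps_i$, so its coordinates belong to $\{0,1,2\}$.

All classes together have $D=\O(r^3)$ coordinates.  Let $N=2^rD$, and let $Q$
be the set of sums of one component from each class, with all coordinates in
$\{0,\dots,N-1\}$.  A sum determines its coordinates.  Indeed, if a sum of
components is zero then each is zero, because they carry different powers of
$B$.  The coefficients of $1$, $u$, and $u^2$ then show in turn that $K$, $L$,
and $M$ vanish.  Thus $Q$ has $m=N^D=2^{\O(r^4)}$ elements.  Each coset of
$\Z g_\nu$ that meets $Q$ contains a $q\in Q$ with $q+g_\nu\notin Q$, and such
a $q$ has a coordinate equal to $N-1$ or $N-2$.  Therefore
\begin{equation}\label{eq:cosets}
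\text{at most $2DN^{D-1}=2^{1-r}m$ cosets of $\Z g_\nu$ meet $Q$.}
\end{equation}

For $p\in Q$ and $1\le j\le r$ define
\[
\xi(p,\lambda)=u_\lambda+\sigma p'(u_\lambda),\qquad
\omega_j=\sigma B^{2j-1/2}\eps_j.
\]
We say that a sum of components {\em follows $\lambda$ at depth $i$} if its
components of depth $i$ add up to an integer multiple of $g_{\lambda|i}$.

\begin{lemma}\label{lem:separate}
Let $p,q\in Q$ and $1\le j\le r$, and put $d=p-q$ and
$\Delta=\xi(p,\lambda)-\xi(q,\mu)$.
\begin{enumerate}
\item[(a)] If $\lambda|j=\mu|j$ and $d\in\Z g_{\lambda|j-1}$, then
$|\Delta|\le\omega_j$.
\item[(b)] If $|\Delta|\le\omega_j$ and $d$ follows $\lambda$ at all depths
greater than $j$, then $d$ follows $\lambda$ at depth $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
All coordinates of $d$ have absolute value less than $N$.  Whenever
$\lambda|j=\mu|j$ we have
\begin{equation}\label{eq:delta}
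\Delta=\sigma d'(u_\lambda)+\O(\eps_{j+1}).
\end{equation}
In case (a), this and (\ref{eq:path}) give
$|\Delta|\le\sigma NB^{2j-1}\eps_j+\O(\eps_{j+1})\le\omega_j$.

For (b), let a bar denote the result of substituting zero for
$\eps_j,\dots,\eps_r$ in an expression.  Then $\bar\Delta=\O(\eps_j)$.  But
$\bar\Delta$ belongs to a finite set of numbers determined before $\eps_j$ was
chosen, so $\bar\Delta=0$.  By algebraic independence we may compare
coefficients of $\sigma$ and $B$ in this equation.  The terms without $\sigma$
give $\bar a_\lambda=\bar a_\mu$, so $\lambda$ and $\mu$ share their first
$j-1$ bits.  The other terms give $\bar f'(\bar u_\lambda)=0$ for every
component $f$ of $d$.

Write $\bar a_\lambda=\eps_0+z$.  For the component $f$ of class $(j,e)$,
direct differentiation gives
\[
\bar a_\lambda\,\bar f'(\bar u_\lambda)
=2B^{2j+e}\bigl(\eps_0(L-Kz)+(M-Lz)\bigr).
\]
Since $L$, $M$, and $z$ do not involve $\eps_0$, we get $L=Kz$ and $M=Kz^2$.
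Thus the components of $d$ of depth $j$ add up to $K_1g_{\lambda|j}+K_2g_\nu$,
where $K_1,K_2$ are integers and $\nu$ is $\lambda|j$ with its last bit
flipped.  We must show that $K_2=0$.

The barred values of $p'(u_\lambda)$ and $q'(u_\mu)$ agree, so
$|u_\lambda-u_\mu|\le\omega_j+\sigma\cdot\O(\eps_j)<\eps_j/18$ by the choice
of $\sigma$.  If the $j$th bits of $\lambda$ and $\mu$ differed, we would have
$|a_\lambda-a_\mu|\ge\eps_j/2$ and $|u_\lambda-u_\mu|\ge\eps_j/18$.  Hence
$\lambda|j=\mu|j$, and (\ref{eq:delta}) yields
$|d'(u_\lambda)|\le2B^{2j-1/2}\eps_j$.

Now consider the contributions to $d'(u_\lambda)$.  Those of the components of
depth less than $j$ vanish when barred, and carry powers of $B$ no larger than
$B^{2j-1}$.  Their total is thus at most $CB^{2j-1}\eps_j$ in absolute value,
where $C$ depends only on $r$.  The multiples of $g_{\lambda|i}$ with $i\ge j$
contribute $\O(\eps_{j+1})$, by (\ref{eq:path}).  The only other contribution
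is $K_2g'_\nu(u_\lambda)$, and
\[
|g'_\nu(u_\lambda)|\ge 2B^{2j}\frac{a_\nu}{a_{\lambda|j}}\,\eps_j
-\O(\eps_{j+1})\ge\tfrac12B^{2j}\eps_j .
\]
As $B$ is large, these bounds force $K_2=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:parabolas}]
We may assume that $\sigma|q''|\le1/2$ for all $q\in Q$.  Our polynomials are
the Moreau envelopes \cite{Mor}
\[
P_q(\xi)=\min_u\Bigl(q(u)+\frac{(\xi-u)^2}{2\sigma}\Bigr),\qquad q\in Q.
\]
Each has degree at most two.  They are distinct, because the minimum is
attained at $u=\xi-\sigma P_q'(\xi)$, where
$q(u)=P_q(\xi)-\sigma P_q'(\xi)^2/2$, and this recovers $q$ from $P_q$.  Let
$Z$ consist of the points
\[
\zeta(p,\lambda)=\bigl(\xi(p,\lambda),\
p(u_\lambda)+\tfrac\sigma2p'(u_\lambda)^2\bigr),\qquad
p\in Q,\ \lambda\in\{0,1\}^r.
\]
Adding $g_\lambda$ to $p$ does not move this point, so $|Z|\le2m$ by
(\ref{eq:cosets}).  Completing the square shows that the height of
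$\zeta(p,\lambda)$ above the graph of $P_q$ is
\begin{equation}\label{eq:gap}
d(u_\lambda)+\frac{\sigma\,d'(u_\lambda)^2}{2(1+\sigma q'')},
\qquad\text{where } d=p-q.
\end{equation}

Order $Q$ lexicographically, with deeper coordinates more significant, and
identify its elements with the times $1,\dots,m$.  For $1\le j\le r$, a {\em
$j$-phase} is a maximal subset of $Q$ whose members agree in all coordinates
of depth at least $j$.  It is a set of consecutive times.  The {\em window} of
a $j$-phase is the union of the closed intervals of radius $\omega_j$ centered
at $\xi(q,\mu)$, for all $q$ in the phase and all $\mu$.  Let $H_q$ consist of
the maximal intervals in the complements of the windows of the $r$ phases
containing $q$.

Fix a string $\nu$ of length $j$ and a coset of $\Z g_{\nu|j-1}$.  The
elements $q$ of $Q$ in this coset lie in one $j$-phase.  By
Lemma~\ref{lem:separate}(a), the intervals for these $q$ and for all $\mu$
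extending $\nu$ have a connected union.  By (\ref{eq:cosets}), the windows of
all $j$-phases therefore have at most $2^{j+1-r}m$ connected pieces in total.
Summing over $j$ gives at most $4m$ pieces, and so at most $8m$ complementary
intervals.  Each is added once and removed at most once, for at most $16m$
changes.

At time $q$ the points $\zeta(q,\lambda)$ are visible, and by (\ref{eq:gap})
they lie on $P_q$.  There are $2^r$ of them, since $u+\sigma q'(u)$ is
strictly increasing.

Let $\zeta(p,\lambda)$ be any point visible at time $q$, and put $d=p-q$.  For
each $j$, its abscissa is within $\omega_j$ of some $\xi(\hat q,\mu)$ with
$\hat q$ in the $j$-phase of $q$.  The components of $p-\hat q$ and of $d$
agree at depths $j$ and greater.  Applying Lemma~\ref{lem:separate}(b) for
$j=r,r-1,\dots,1$, we find that $d$ follows $\lambda$ at all these depths.  It
does so trivially at depth zero.  Thus $d=\sum_iK_ig_{\lambda|i}$, with
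integers $|K_i|<N$.  If $K_i=0$ for all $i<r$, then (\ref{eq:gap}) is zero.
Otherwise let $i<r$ be least with $K_i\ne0$.  By (\ref{eq:path}),
$d(u_\lambda)=\O(\eps_{i+2})$ and $|d'(u_\lambda)|\ge\eps_{i+1}/2$, so
(\ref{eq:gap}) is at least $\sigma\eps_{i+1}^2/12-\O(\eps_{i+2})>0$.  Hence no
visible point is below $P_q$.

Finally, suppose $\zeta(p,\lambda)$ and $\zeta(q,\mu)$ have the same abscissa.
Then both are visible at both times $p$ and $q$.  Neither can be below the
other, so they are the same point.
\end{proof}

\begin{theorem}\label{thm:lower}
For infinitely many $n$ there is a sequence of $n$ insertions and deletions,
starting from the empty set, on which every algorithm that certifies the width
takes $n\cdot2^{\Omega(\log^{1/4}n)}$ steps.
\end{theorem}

\begin{proof}
We first turn the parabolas of Lemma~\ref{lem:parabolas} into disks.  Put
$\theta=2\arctan(\delta\xi)$, with $\delta>0$ so small that $|\theta|<\pi/6$
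at all abscissae $\xi$ of $Z$, and let $e_\theta=(-\sin\theta,\cos\theta)$.
By the half-angle formulas there are distinct pairs
$(z_t,\rho_t)\in\R^2\times\R$ such that
\[
\frac{P_t(\xi)}{1+\delta^2\xi^2}=\langle z_t,e_\theta\rangle+\rho_t .
\]
For a large number $R$, let $C_t$ be the disk with center $z_t$ and radius
$w_t=R+\rho_t$.  To each $(\xi,\eta)\in Z$ assign the halfplane
\[
\{y:\ \langle y,e_\theta\rangle\le R+\eta/(1+\delta^2\xi^2)\}.
\]
It contains $C_t$ exactly when $(\xi,\eta)$ is on or above $P_t$, with
tangency exactly when $(\xi,\eta)$ is on $P_t$.  Add {\em spare} halfplanes
$\langle y,e_\theta\rangle\le R+\max_t(|z_t|+|\rho_t|)$, which contain all the
disks.  We place one at an angle between each two consecutive angles of $Z$,
and one at each of $\pm\pi/6$ and $\pm\pi/2$.

The set $S$ at time $t$ has three kinds of points.  It contains the
intersection of the boundaries of each two halfplanes with consecutive angles.
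For each interval of $H_t$ that hides a nonempty run of points of $Z$, it
contains the intersection of the boundaries of the spare halfplanes
immediately before and after that run.  Finally it contains $z_t$, which is
deleted again before we move to time $t+1$.  These sets can be produced by
$n=\Theta(m)$ updates.

When scaled by $1/R$, the boundary lines tend to distinct tangents of the unit
circle as $R$ grows, and each $z_t$ tends to the origin.  For large $R$ two
properties follow.  First, an intersection point of two boundaries lies inside
every halfplane whose angle is not between theirs.  So each visible halfplane
contains $S$.  Second, for each angle $\theta$ of $Z$, the point $z_t$ is the
unique minimizer of $\langle y,e_\theta\rangle$ over $S$.  This holds because
the other scaled points tend to positive multiples of vectors $e_\psi$ with
$|\psi|\le\pi/3$.

Every $\theta\in[-\pi/2,\pi/2]$ lies between the angles of two halfplanes that
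contain $C_t$ and whose boundaries meet at a point of $S$.  Indeed, we can use
two consecutive halfplanes, unless one of them is hidden, in which case we use
the spare halfplanes around its run.  So $S$ extends at least as far as $C_t$
in each direction $e_\theta$.  Since $z_t\in S$, the width is at least $w_t$.
Each visible halfplane tangent to $C_t$ has a hull edge on its boundary, and
gives a strip of width exactly $w_t$.  Let $\ell_t$ be the line of $z_t$.  We
have shown that $\width(S)=w_t$, and that there is a set $X_t$ of $2^r$
breakpoints at which
\[
F_S=\ell_t+w_t\phi\qquad\text{and}\qquad F_{-S}=-\ell_t,
\]
the latter value being attained only by $z_t$.

Now consider the derivation of the estimate that certifies the width at time
$t$.  All estimates in it are true of the current set $S$.  Call an estimate
{\em tight} at $x\in X_t$ if $x$ is in its domain and equality holds there.
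If an estimate made by the second rule is tight at $x$, so are both its
premises.  If one made by the third rule is tight at $x$, so is at least one
premise.  Call an estimate in this derivation {\em heavy} if it is for $F_S$
or $F_S+F_{-S}$ and is tight at three or more members of $X_t$.  Three points
determine a curve, so the curve of a heavy estimate is $\ell_t+w_t\phi$ or
$w_t\phi$ respectively.  In particular it is not made by the first rule.

The final estimate is tight at all of $X_t$.  For each $x\in X_t$, follow
premises for $F_S$ or $F_S+F_{-S}$ that are tight at $x$, until reaching one
that is not heavy.  A heavy estimate has at most two premises, and at most two
of these walks can end at any one premise.  So there are at least $2^r/4$
heavy estimates.

No estimate is heavy at two different times.  For an estimate for $F_S$, the
curve determines $(z_t,w_t)$ and hence $t$.  From a heavy estimate for the
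sum, tight premises lead to a tight estimate for $F_{-S}$ made by the first
rule.  That estimate uses $z_t$, so the heavy estimate is unavailable after
time $t$.  The algorithm therefore takes at least $m2^r/4$ steps, where
$m=\Theta(n)$ and $r=\Omega(\log^{1/4}n)$.
\end{proof}

\section{Conclusions and Open Problems}

The exact width of a planar point set can be maintained in subpolynomial
worst-case time, however much the hull changes.  For algorithms that certify
the width, the best possible number of steps per update lies between
$2^{\Omega(\log^{1/4}n)}$ and $2^{\O(\log^{1/2}n)}$.  Which exponent is
correct?  The exponent $1/4$ comes from the rank $\O(r^3)$ of our lattice of
parabolas, and a construction of lower rank would raise it.

Theorem~\ref{thm:lower} says nothing about algorithms outside this model, and
its point sets have coordinates of very high precision.  Can an unrestricted
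algorithm achieve polylogarithmic update time, perhaps for integer coordinates
of $\O(\log n)$ bits?

Finally, the tree of Section~\ref{sec:tree} does not depend on the function
being minimized, but the search of Section~\ref{sec:curves} relies on two
curves crossing at most twice.  This suffices for the perimeter of an
enclosing rectangle.  Can the minimum {\em area} of an enclosing rectangle
also be maintained in subpolynomial time?

\end{document}
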